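\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{alg}{Algorithm}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sym}{\mathbin{\triangle}}
\setlist{itemsep=1pt,topsep=3pt}

\title{Fully Dynamic Correlation Clustering with Vertex Updates:\\ A $(4/3+\eps)$-Approximation in Optimal Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
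\maketitle

\begin{abstract}
We give a fully dynamic algorithm for min-disagreement correlation clustering under arbitrary \emph{vertex} insertions and deletions. It maintains a $(4/3+\eps)$-approximation with high probability in $O(\log n)$ expected amortized update time, against a white-box adversary and for update sequences of any length. The best previous result was an unspecified constant factor in polylogarithmic time. Our update time is optimal for every constant factor, and both randomization and amortization are necessary.

The algorithm is a black-box reduction. Any ratio achievable in near-linear time on \emph{static graphs of bounded degree} can be maintained, up to $\eps$, under vertex updates on arbitrary graphs. The factor $4/3$ comes from a linear-time version of a recent rounding of the cluster LP.
\end{abstract}

\section{Introduction}

Correlation clustering \cite{BBC} is the problem of partitioning items when every pair is labeled similar or dissimilar. Writing the similar pairs as the edges of a graph, we want to minimize the number of edges between clusters plus the number of non-edges inside clusters. The Pivot algorithm gives a $3$-approximation \cite{ACN}. The cluster LP led to $1.485+\eps$ \cite{CCL24} and then $1.3865+\eps$ \cite{GS}. Azizeddin and Kipouridis \cite{AK} recently showed that its integrality gap is exactly $4/3$, and reached $4/3-10^{-63}$ with a semidefinite program. In $\widetilde O(n)$ time with adjacency-list access, the best ratio we know of is $1.3865+\eps$ \cite{CCL25,GS}.

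When the graph changes one \emph{edge} at a time, much of this carries over. Pivot can be maintained in polylogarithmic time \cite{BDH}, and in constant time at the loss of $\eps$ \cite{DMM24}. Cao et al.\ \cite{CCL26} turn the fast static algorithms into edge-dynamic ones with essentially the same ratios.

\paragraph{Vertex insertions/deletions.}
A vertex update can change $\Theta(n)$ edges, so a fast algorithm cannot even read it. Cohen-Addad, Lattanzi, Maggiori and Parotsidis \cite{CLMP} obtained a large constant factor in polylogarithmic time for arbitrary insertions and random deletions. Dalirrooyfard, Makarychev and Mitrovi\'c \cite{DMM25} obtained $20+\eps$ for insertions and a weaker form of random deletions. Braverman, Dharangutte, Fan, Wang, Xie and Zhou \cite{BDF} were the first to allow arbitrary deletions. They maintain an unspecified constant factor in polylogarithmic amortized time over polynomially many updates. This leaves the following question.
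\begin{quote}\centering\emph{Do vertex updates force a worse approximation than the static problem, and how much time per update do they really need?}\end{quote}

\subsection{Our Contributions}

We determine the update time, and show that the ratio is a purely static matter.

\begin{theorem}\label{thm:main}
Fix $\eps,c>0$. There is a randomized algorithm that explicitly maintains a clustering under arbitrary vertex insertions and deletions in $O(\log n)$ expected amortized update time. For every $t$, the clustering after update $t$ is a $(4/3+\eps)$-approximation with probability at least $1-n^{-c}$. This holds against a white-box adversary.
\end{theorem}

For polynomially many updates, a union bound gives correctness at all times, and the amortized time is also $O(\log^2n)$ with high probability. Theorem~\ref{thm:main} follows from a general reduction.

\begin{definition}
Let $1\le\alpha\le3$, and let $T\ge1$ be nondecreasing with $T(2m)=O(T(m))$. An \emph{$(\alpha,T)$-solver} provides, for all fixed $\Delta$ and $\eps'>0$, an algorithm that clusters any $m$-vertex graph of maximum degree $\Delta$ in time $O(mT(m))$ with expected cost at most $\alpha\,\OPT+\eps'm$.
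\end{definition}

\begin{theorem}\label{thm:reduction}
Given an $(\alpha,T)$-solver, Theorem~\ref{thm:main} holds with ratio $\alpha+\eps$ and update time $O(T(n)\log n)$.
\end{theorem}

Conversely, a dynamic algorithm gives a solver by inserting the vertices one at a time. So polylogarithmic update time and near-linear static time on bounded-degree graphs admit the same ratios, up to $\eps$. Appendix~\ref{app:solver} builds a $(4/3,1)$-solver from the partly computer-assisted analysis of \cite{AK}, which proves Theorem~\ref{thm:main}. Nothing else depends on \cite{AK}. As a by-product we get a static $(4/3+\eps)$-approximation in $O(n\log n)$ time on all graphs.

\begin{theorem}\label{thm:lower}
Consider algorithms that maintain any fixed constant approximation against an oblivious adversary.
\begin{enumerate}[label=(\alph*)]
\item Failure probability $1/n$ per update requires $\Omega(\log n)$ expected amortized update time.
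\item Deterministic algorithms require $\Omega(n)$ amortized update time.
\item Failure probability $1/3$ per update requires $\Omega(n^{1/4})$ worst-case update time.
\end{enumerate}
\end{theorem}

We do not reach the polynomial-time ratio $4/3-10^{-63}$. By Theorem~\ref{thm:reduction}, a near-linear-time version of that algorithm on bounded-degree graphs would suffice. Our hidden constants grow very quickly with $1/\eps$.

\section{Technical Overview}

\paragraph{From relative to additive error.}
Sampling makes additive errors, so we first set aside the part of the graph where these are unaffordable. As in sparse-dense decompositions \cite{CLM,AW,CLLN}, we keep near-cliques, called \emph{atoms}, and put the other vertices in a \emph{pool}. A pool vertex has a weight, roughly its degree when it was last examined. We keep the total pool weight $W$ at $O(\OPT)$, so an error of a small multiple of $W$ is harmless.

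Four devices here come from \cite{BDF}. Clusters are left alone until a constant fraction of them changes. A new cluster evicts the vertices strongly attached to it. Degree level $2^i$ is inspected every $\Theta(2^i)$ updates. New clusters pay for their evictions in advance.

\paragraph{Ownership.}
Weights cannot track degrees, since a few new vertices can be adjacent to everything. However, a vertex of weight $w$ always has at most $w$ edges to vertices examined before it. This orientation replaces a degree bound. It lets us split the problem into \emph{bands} of comparable weight, solve them separately, and let heavier bands override lighter ones, much as Gupta and Peng \cite{GP} do for weighted matching. A band is recomputed after a small fraction of it has changed, in the spirit of \cite{CCL26}.

\paragraph{Recomputing a band.}
There are two obstacles. First, the adjacency lists may have become too long to sample from. We show that the band is then irrelevant, and simply wait. Second, the atoms attached to a band may be far larger than the band. We replace most of them by a penalty that a vertex pays for not joining its best atom.

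We then sample vertices until the degree is constant, call the solver, and extend its answer by rounds of best responses. Vertex sampling and such extensions are classical for dense problems \cite{GGR,AFKK} and are known in sparser settings \cite{BHHS,BDV,BK}. We need a version with constant degree, unboundedly many clusters and an arbitrary solution on the sample.

\paragraph{Logarithmic time.}
A vertex may pass through $\log n$ bands, so it cannot pay $\log n$ in each for high-probability guarantees. Our static routine pays that factor only on the sample. A band of weight $\theta$ then costs $O(1+(\log n)/\theta)$ per vertex, and these costs sum to $O(\log n)$.

\section{Preliminaries}

\paragraph{Notation.}
Let $N[v]$ be the closed neighborhood of $v$ in $G=(V,E)$, and let $d(v)=|N[v]|$. We write $e(A,B)$ for the number of edges between $A$ and $B$. The \emph{value} $\val(S)$ of a set is its number of edges minus its number of non-edges. For a clustering, $\Val(\cC)=\sum_{S\in\cC}\val(S)$, so $\cost(\cC)=|E|-\Val(\cC)$. We fix constants
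\[ \eps\gg\eta\gg\beta\gg\delta\gg\xi\gg1/M\gg1/\Lambda\gg\kappa, \]
each small enough in terms of the earlier ones, with $\xi,M,\Lambda$ powers of two. In error bounds, $O(\cdot)$ hides absolute constants. In running times, sample sizes and event counts it may depend on $\eps$ and $c$.

\subsection{The Problem Description and the Model}

We use the model of \cite{CLMP,BDF}. The graph starts empty and never has more than $n$ vertices, with names in $[n]$. An update inserts or deletes a vertex with all its edges, and the algorithm is told its name. In constant time the algorithm can query a degree, the $i$-th entry of an adjacency list, or whether a pair is an edge. The order of the lists is arbitrary and may change at every update. The algorithm runs on a word RAM and stores a cluster label for every vertex. A white-box adversary \cite{ABJ} sees its whole state and all past random bits before choosing each update.

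\subsection{Standard Tools}

To \emph{estimate} a quantity means to average $O(\log n)$ fresh samples. This has any fixed additive accuracy with high probability (w.h.p.). We use the inequalities of Chernoff, Hoeffding and McDiarmid, and the bound
\begin{equation}\label{eq:max}
\E\max_i|Y_i-\E Y_i|\le\Bigl(\sum_i\operatorname{Var}Y_i\Bigr)^{1/2}.
\end{equation}
Optimal clusterings are \emph{half-dense}: $e(P,S\setminus P)\ge|P||S\setminus P|/2$ for every cluster $S$ and $P\subseteq S$, since otherwise splitting $S$ would help. Define
\[ \rho(u,v)=1-\frac{|N[u]\cap N[v]|}{\max\{d(u),d(v)\}},\qquad \varphi(v)=\frac1{d(v)}\sum_{u\in N[v]}\rho(u,v). \]
Both have unbiased $\{0,1\}$ estimators that take constant time. One update changes $\varphi(v)$ by $O(1/d(v))$. Also, $|N[u]\sym N[v]|/\max\{d(u),d(v)\}$ lies between $\rho(u,v)$ and $2\rho(u,v)$.

\begin{lemma}\label{lem:phi}
$\sum_v d(v)\varphi(v)\le6\,\OPT$.
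\end{lemma}
\begin{proof}
The sum is that of $\rho(u,v)$ over ordered adjacent pairs. Let $c(v)$ count the disagreements at $v$ in an optimal clustering, so that $\sum_vc(v)=2\,\OPT$. Cut edges contribute at most $2\,\OPT$. An uncut edge has $\rho(u,v)\le c(u)/d(u)+c(v)/d(v)$, and these terms total at most $4\,\OPT$.
\end{proof}

\section{Correlation Clustering with a Weighted Decomposition}

\subsection{The weighted decomposition}

\begin{definition}\label{def:dec}
A \emph{weighted decomposition} partitions $V$ into a pool $U$ and atoms. Every vertex has a distinct timestamp and a weight $w(v)\in\{1,2,4,\dots\}$ with $w(v)\le4n$. A pair is \emph{owned} by its endpoint with the later timestamp. There are thresholds $\theta_0=\xi^4$ and $1\le\theta_1<\dots<\theta_J$, all powers of two, with $\theta_J\ge4n/\xi$. With $W=\sum_{v\in U}w(v)$, we require:
\begin{enumerate}[label=(D\arabic*)]
\item Each $v\in U$ owns at most $w(v)$ edges.
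\item The members of an atom $K$ share a weight $w(K)\in[\frac32|K|,5|K|]$. Each has at most $2\eta|K|$ non-neighbors in $K$ and owns at most $2\beta|K|$ edges leaving $K$.
\item For $v\notin K$, at most $3\eta|K|$ edges between $v$ and $K$ are owned by members of $K$.
\item $W\le200\,\OPT/\delta^2$.
\item The pool vertices whose weight lies in some \emph{margin} $(\xi^3\theta_j,\theta_j/\xi^3]$ have total weight at most $\xi^3W$.
\end{enumerate}
\end{definition}

A pair is \emph{inner} if it lies in one atom, and \emph{outer} otherwise. The \emph{baseline} $\cB$ consists of the atoms and the pool vertices as singletons. It pays for the outer edges and the inner non-edges.

\emph{Band $j$} consists of the vertices with weight in $(\theta_{j-1},\theta_j]$, and $U_j$ is its set of pool vertices. Lighter vertices are \emph{guests} of band $j$. A \emph{band graph} for band $j$ is a graph on vertices of weight at most $\theta_j$ in which the atoms of the band are cliques, and every other edge is an edge of $G$ with an endpoint in $U_j$. The \emph{gain} of a clustering of a band graph $H$ is its value minus $\sum_K\binom{|K|}2$, summed over these atoms. Let $\Gamma(H)$ be the maximum gain.

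Every vertex of a band graph owns at most $\theta_j$ edges. Hence, as in \cite{CCMU},
\begin{equation}\label{eq:size}
\text{sets of size above $5\theta_j$ have negative value, and deleting a vertex changes $\Gamma$ by at most $5\theta_j$.}
\end{equation}
Let $H_j$ be the band graph on all vertices of weight at most $\theta_j$ that keeps those edges at $U_j$ whose owner is in band $j$.

\subsection{Approximation analysis of the weighted decomposition}

\begin{theorem}\label{thm:bands}
$\cost(\cB)=O(\OPT/\delta^2)$ and $\sum_j\Gamma(H_j)\ge\cost(\cB)-(1+O(\eta))\OPT$.
\end{theorem}
\begin{proof}
Fix an optimal clustering $\cC^*$. Call a pair \emph{kept} if $\cC^*$ puts it in one cluster, and \emph{separated} otherwise. Let $o^+,o^-$ count the kept outer edges and non-edges. Let $i^+,i^-$ count the separated inner edges and non-edges. Then
\begin{equation}\label{eq:diff}
\cost(\cB)-\OPT=o^+-o^--i^++i^-.
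\end{equation}

\emph{Stray vertices.} A member of $K$ is \emph{stray} if its cluster contains at most half of $K$. It then has at least $|K|/3\ge w(K)/15$ disagreements, so the stray vertices have total weight at most $30\,\OPT$. Every separated inner pair has a stray endpoint. By (D2), $i^-=O(\eta)\OPT$.

\emph{Edges owned by atoms.} Call $(v,K)$ \emph{heavy} if $v\in U$ has at least $|K|/4$ neighbors in $K$. By (D3), $v$ then owns at least $|K|/5$ of these edges, which is at least half of them, and $w(v)\ge w(K)/25$. Let $Y$ be the set of kept outer edges that are owned by an atom member and do not belong to a heavy pair. We claim $|Y|=O(\eta)\OPT$.

Stray vertices own $O(\beta)\OPT$ edges of $Y$. Group the others by the atom $K$ of the owner and the other endpoint $v$. A group has at most $3\eta|K|$ edges, and the cluster $S$ of $v$ contains more than half of $K$.
\begin{itemize}
\item If $v$ has at least $|K|/4$ non-neighbors in $S\cap K$, charge the group to these disagreements. Each is charged by at most two groups.
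\item Otherwise $v$ has more than $|K|/4$ neighbors in $S\cap K$. As $(v,K)$ is not heavy, $v$ is in an atom. It owns at least $|K|/5$ of these edges, and they lie in $Y$. Charge the group to them. Each is charged by one group.
\end{itemize}
Thus $|Y|\le O(\eta)\OPT+15\eta|Y|$, proving the claim. By (D1), $o^+\le|Y|+2W$. Now \eqref{eq:diff} and (D4) give the first statement. In particular, $O(\xi)(W+\OPT+\cost(\cB))$ is $O(\eta)\OPT$; we call such quantities \emph{negligible}.

\emph{Lost edges.} A cluster of size $s$ is \emph{safe for band $j$} if $\theta_{j-1}/\xi^2<s\le\xi\theta_j$. A kept outer edge is \emph{lost} unless its cluster is safe for some band $j$ and the edge belongs to $H_j$. Consider the following classes of kept outer edges outside $Y$, with $s$ the size of their cluster.
\begin{enumerate}[label=(\roman*)]
\item \emph{An endpoint $u$ has $w(u)>s/\xi$.} Then $u$ is in the pool or stray, and it meets at most $\xi w(u)$ kept edges. The total is negligible.
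\item \emph{The owner $u$ has $w(u)<\xi s$.} By half-density, any vertex this light has at least $s/4$ outer edges. So the sum of $s$ over all such vertices is at most $8\cost(\cB)$. Each owns at most $\xi s$ outer edges and lies in at most $\xi s$ inner pairs. Both totals are negligible.
\item \emph{Neither holds.} Then the edge has a pool endpoint $v$ with $\xi^2s\le w(v)\le s/\xi$, namely its owner or the pool vertex of its heavy pair. If the cluster is safe for $j$, the edge is in $H_j$. If it is safe for no band, then $w(v)$ lies in a margin and $v$ meets at most $w(v)/\xi^2$ kept edges. By (D5) the total is negligible.
\end{enumerate}
So the number $\ell$ of lost edges is $O(\eta)\OPT$.

\emph{The solutions.} Cluster $H_j$ as follows. Take the clusters of $\cC^*$ that are safe for $j$, restricted to $H_j$. For each atom of the band, put its remaining members together. Leave the other vertices alone. Every inner pair of the band that this separates is also separated by $\cC^*$. Every non-edge of $H_j$ that it joins is a kept outer non-edge, a lost edge, or an inner pair of guests counted in (ii). Therefore
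\[ \sum_j\Gamma(H_j)\ge(o^+-\ell)-(o^-+\ell)-(i^++i^-)-O(\eta)\OPT, \]
and \eqref{eq:diff} finishes the proof.
\end{proof}

\section{The Algorithm}

\subsection{Maintaining the pool and the atoms}

To \emph{reset} $v$ is to give it a new timestamp and put it in the pool, with weight the least power of two that is at least $d(v)$. \emph{Level $i$} is the list $L_i$ of pool vertices of weight $2^i$. An atom $K$ stores its founding size $s_K$, the number $a_K$ of vertices admitted since, and the number $\ell_K$ of vertices that have left it. Whenever a deletion or the creation of an atom results in $\ell_K\ge\eta s_K$, we \emph{dissolve} $K$ by resetting its remaining members.

An \emph{event} at $v$ is a reset of $v$, its entry into an atom, or its deletion. Resets made in step 2(a) below are \emph{descents}. All other events are \emph{major}.

\begin{alg}[Processing an update]\label{alg:update}\leavevmode
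\begin{enumerate}
\item Reset an inserted vertex. Remove a deleted vertex from the pool or its atom.
\item Level $i$ becomes \emph{due} when $L_i$ changes, or when more than $\delta^32^i$ updates have occurred since it last passed a check. While some level $i$ is due, \emph{check} it. An empty level passes.
\begin{enumerate}
\item Call $v\in L_i$ \emph{stale} if $d(v)\le2^{i-2}$. Estimate the stale fraction within $\delta^2/8$. If the estimate is at least $\delta^2/4$, \emph{scan} $L_i$ and reset every $v$ with $d(v)\le2^{i-1}$.
\item Otherwise estimate the mean of $\varphi$ on $L_i$ within $\delta^2$. If the estimate is at most $2\delta^2$, pick a random $v\in L_i$ and estimate $\varphi(v)$ within $\delta^2$. If the result is at most $7\delta^2$, run Algorithm~\ref{alg:settle} on $v$. The level stays due.
\item If the estimate of the mean exceeds $2\delta^2$, the level \emph{passes} and is no longer due.
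\end{enumerate}
\item Run Algorithm~\ref{alg:bands}.
\end{enumerate}
\end{alg}

\begin{alg}[Settling a pool vertex $v$ with $\varphi(v)\le8\delta^2$]\label{alg:settle}\leavevmode
\begin{enumerate}
\item Find the most frequent atom $K$ among $O(\log n)$ samples from $N[v]$, and estimate $|N[v]\cap K|/d(v)$. This either certifies $|N[v]\sym K|\le\beta|K|$, or shows that every atom $K'$ has $|N[v]\sym K'|>\beta|K'|/2$. In the first case, if $a_K+1\le\eta s_K$, \emph{admit} $v$ to $K$ with a new timestamp and stop.
\item By estimating each $\rho(u,v)$, find $Q\subseteq N[v]$ containing every $u\in N[v]$ with $\rho(u,v)\le\delta$ and none with $\rho(u,v)>2\delta$.
\item By reading the lists of $O(\log n)$ random members of $Q$, find $A\subseteq V\setminus Q$ containing every outside vertex with at least $\eta|Q|$ neighbors in $Q$ and none with fewer than $\eta|Q|/2$.
\item \emph{Create} the atom $Q$. Its members get new timestamps, and their weight is the least power of two that is at least $2|Q|$. Then reset the vertices of $A$.
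\end{enumerate}
\end{alg}

By Markov's inequality, $|N[v]\setminus Q|\le8\delta d(v)$. Hence
\begin{equation}\label{eq:Q}
|N[u]\sym Q|\le15\delta|Q|\quad\text{for all }u\in Q,\qquad\text{and so}\qquad |A|\le30\delta|Q|/\eta.
\end{equation}
An admission takes $O(\log n)$ time and a creation takes $O(|Q|\log n)$ time.

\subsection{Two static subroutines}

A \emph{penalized instance} $(F,g)$ is a graph with integers $g(x)\ge0$ on its vertices. The cost of a clustering is its number of disagreements plus $g(x)$ for every $x$ that is \emph{not} a singleton. Its value $\Val_{F,g}$ is its value in $F$ plus $g(x)$ for every singleton $x$. Cost and value add up to $|E(F)|+\sum_xg(x)$. A \emph{list of $D$ slots} for a vertex contains each neighbor once, and is blank elsewhere.

\begin{lemma}[Solving]\label{lem:solve}
Let $(F,g)$ have $m\ge D$ vertices, where $m=O(n+D)$. Suppose $g\le D$, and we have pair queries and lists of $D$ slots. For every fixed $\kappa'>0$, we can find a clustering whose cost is w.h.p.\ at most $\alpha\,\OPT(F,g)+\kappa'mD$, in expected time $O(m+(m/D)T(n)\log n)$.
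\end{lemma}

The second subroutine shrinks a band graph to a penalized instance. Its input is a graph $H$ with a set $V_0$ of $h\ge1$ \emph{home} vertices, each with a list of $D$ slots. The graph $H-V_0$ is a disjoint union of cliques of size at most $D$, with known names and member lists. Gain and $\Gamma(H)$ are defined relative to these cliques.

\begin{alg}[Localization]\label{alg:local}\leavevmode
\begin{enumerate}
\item For a large constant $k$, draw $m=\lceil k(h+\log n)\rceil$ random pairs of a home vertex and a slot. Let $\hat e(A,B)$ be $hD/m$ times the number of draws that lead from $A\subseteq V_0$ to $B$.
\item If $h\ge\kappa D$, \emph{mark} each $u\notin V_0$ with $\hat e(V_0,u)\ge\kappa D/8$, and \emph{open} each clique $K$ with $\hat e(V_0,K)\ge\kappa^3|K|D$. Unopened cliques are \emph{closed}. Let $X$ consist of $V_0$, the marked vertices and the opened cliques.
\item Let $F$ be the graph on $X$ formed by the edges at $V_0$ and the opened cliques.
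\item A marked member $u$ of a closed clique $K$ gets \emph{target} $K$ and $g(u)=|K\setminus X|$. For $v\in V_0$, maximize $\min\{|K|,2\hat e(v,K)-|K|\}$, rounded to the nearest integer, over closed $K$. If the maximum is at least $\kappa D$, it is $g(v)$ and the maximizer is the target $K_v$. All other vertices have $g=0$ and no target.
\end{enumerate}
\end{alg}

This takes $O(h+\log n)$ time, with $F$ kept implicit, and $|X|\le h(1+8/\kappa+1/\kappa^3)$. A clustering of $X$ \emph{lifts} to $H$: each closed $K$ contributes the cluster $K\setminus X$, and singletons with target $K$ join it. Put
\[ b=\sum_{K\text{ opened}}\binom{|K|}2+\sum_{x\in X\setminus V_0}g(x). \]

\begin{lemma}[Localization]\label{lem:local}
Each clique is the target of at most $\kappa D$ vertices, and one-vertex cliques are never targets. Moreover, w.h.p.:
\begin{enumerate}[label=(\alph*)]
\item the lift of every clustering $\cC$ of $X$ has gain at least $\Val_{F,g}(\cC)-b-O(\kappa hD)$;
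\item $\max_\cC\Val_{F,g}(\cC)-b\ge\Gamma(H)-O(\kappa hD)$;
\item $\sum_{v\in V_0}g(v)\le\sum_ve(v,K_v\setminus X)+O(\kappa hD)$, the second sum being over home vertices with a target.
\end{enumerate}
\end{lemma}

\subsection{Maintaining the bands}

\emph{Block $j$} is the weight range $[2^{(j-1)M},2^{jM})$, and $J=\lceil\log_2(4n)/M\rceil+2$. The margin of $\theta_j$ will lie in block $j$. Each index $j\in[J]$ stores the number $n_j$ of pool vertices that were in blocks $j-1,j,j+1$ at its last renewal, and a counter $c_j$. Band $j$ may store a vertex set $X_j$ and labels for its members.

An event at $v$ \emph{strikes} $v$ from every $X_j$ containing it and removes the corresponding label. The one exception is that a descent does not strike a guest. The counter $c_j$ counts the events whose vertex has old or new weight in blocks $j-1,j,j+1$, and the guests struck from $X_j$.

In band $j$ put $D=\Lambda\theta_j$, and call $v$ \emph{hidden} if $d(v)>D$. To \emph{test} a set $Y$ of size $O(h')$ \emph{at scale $h'$}, estimate its number of hidden vertices within $h'/(2\sqrt\Lambda)$. The test succeeds if the estimate is at most $h'/\sqrt\Lambda$.

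\begin{alg}[Bands]\label{alg:bands}\leavevmode
\begin{enumerate}
\item \emph{Renew} each index $j$ with $c_j>\kappa n_j$. Recompute $n_j$ and set $c_j=0$. Among $\lceil4/\xi^3\rceil$ fixed candidates for $\theta_j$ with disjoint margins in block $j$, choose the one whose margin has least pool weight. Erase the sets and labels of bands $j$ and $j+1$, and put both in stage~I.
\item A band in stage I or II is \emph{waiting}. It runs its test on entering the stage, and again every $\theta_j$ updates until the test succeeds.
\item \emph{Stage I.} If $U_j=\emptyset$, the band is \emph{built}, with no labels. Otherwise test $U_j$ at scale $h'=|U_j|$. On success, let $V_0$ be the non-hidden part of $U_j$. The \emph{snapshot} $H$ is the band graph on all vertices of weight at most $\theta_j$ except $U_j\setminus V_0$, with all edges at $V_0$. Its cliques are the atoms of the band and the single guests. Run Algorithm~\ref{alg:local}, set $X_j=X$, and enter stage II.
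\item \emph{Stage II.} Test $X_j$ at the same scale $h'$. On success, let $X'$ be the set of non-hidden members of $X_j$.
\begin{enumerate}
\item Find a clustering $\cC'$ of $(F,g)$ restricted to $X'$, with cost at most $\alpha$ times the optimum plus $\kappa hD$. If $h<\kappa D$, use singletons. Otherwise use Lemma~\ref{lem:solve}.
\item Add $X\setminus X'$ as singletons. Break clusters larger than $5\theta_j$ into singletons. Then turn the guests in clusters smaller than $\theta_{j-1}/\xi$ into singletons.
\item Label each member of $X_j$, except singleton guests, by its cluster in the lift. The cluster containing $K\setminus X$ is labeled $K$, and all other labels are new. The band is now \emph{built}.
\end{enumerate}
\end{enumerate}
\end{alg}

In step 4(a), singletons cost at most $h^2\le\kappa hD$ when $h<\kappa D$. Otherwise we pad to $O(h)$ vertices and choose $\kappa'$ accordingly. Lists of $2D$ slots come from the adjacency lists in $G$ and the stored member lists of the opened cliques.

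\paragraph{The output.}
The label of a vertex comes from the highest band that labels it. If there is none, it is the name of its atom, or a private label. One bit mask per vertex lets us update this in constant time per label change.

\section{Correctness of the Decomposition}

Until Section~\ref{sec:robust} we assume that all estimates and subroutines meet their guarantees.

\begin{lemma}\label{lem:dec}
Properties (D1)--(D3) hold between the operations of Algorithm~\ref{alg:update}. After each update, (D4) and (D5) hold as well, and
\begin{equation}\label{eq:nj}
\sum_jn_j2^{jM}\le6\cdot2^{2M}W.
\end{equation}
\end{lemma}
\begin{proof}
If $v$ owns $uv$, then $u$ has had no event since the last event of $v$. So the edge was already present at that event, and $u$ has not changed its place since. This gives (D1).

An atom always has $(1-\eta)s_K\le|K|\le(1+\eta)s_K$. When a vertex joins $K$, it has at most $\beta(1+\eta)s_K$ non-neighbors inside and at most as many neighbors outside. At most $\eta s_K$ vertices join later. This gives (D2).

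For (D3), admitted members own at most $\eta s_K$ edges to $v$. If a founding member owns an edge to $v$, then $v$ predates $K$ and was not in $A$. So $v$ has fewer than $\eta s_K$ neighbors among the founders.

When level $i$ last passed, its stale fraction was below $\delta^2/2$ and its mean of $\varphi$ was at least $\delta^2$. So the sum of $\varphi$ over its non-stale vertices was at least $\delta^2|L_i|/2$. Since then $L_i$ has not changed, and at most $\delta^32^i$ updates have occurred. These vertices still have $d(v)\ge2^{i-3}$, and $\varphi(v)$ has moved by $O(\delta^3)$. Hence $\sum_{v\in L_i}d(v)\varphi(v)\ge\delta^22^i|L_i|/32$. Lemma~\ref{lem:phi} gives (D4).

As $c_j\le\kappa n_j$, blocks $j-1,j,j+1$ now contain at least $n_j/2$ pool vertices, each of weight at least $2^{(j-2)M}$. This gives \eqref{eq:nj}. At its renewal, margin $j$ held at most a $\xi^3/4$ fraction of the pool weight of block $j$. Both weights have since changed by at most $\kappa n_j2^{jM}$, so \eqref{eq:nj} gives (D5).
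\end{proof}

\section{Correctness of the Static Subroutines}

\subsection{Localization}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $t_K$ vertices have target $K$; note that $|K\cap X|\le t_K$ for closed $K$. Suppose $h\ge\kappa D$. A closed $K$ has at most $8\kappa^2|K|$ marked members. A home vertex with target $K$ has $\hat e(v,K)\ge\kappa D/2$, so there are at most $2\kappa^2|K|$ of those. Thus $t_K\le10\kappa^2|K|$, and $\sum_Kt_K\le9h/\kappa$. If instead $h<\kappa D$, then $\sum_Kt_K\le h$, and targets have size at least $\kappa D>1$. In both cases the first assertions hold and
\begin{equation}\label{eq:t}
\sum_Kt_K^2=O(\kappa hD).
\end{equation}

Let $\err(v)=4\max_K|\hat e(v,K)-e(v,K)|$. The rounded quantity in step 4 is within $\err(v)$ of the integer $2e(v,K)-|K|$. By \eqref{eq:max}, $\E\err(v)\le4D/\sqrt k$. One draw changes $\sum_v\err(v)$ by $O(hD/m)$, so w.h.p.\ $\sum_v\err(v)\le\kappa hD$.

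The value added when $v$ joins $K\setminus X$ is within $|K\cap X|\le\kappa D$ of $2e(v,K)-|K|$, and it is at most $e(v,K\setminus X)$. This proves (c). For a marked member $u$ of $K$, the added value is exactly $g(u)$. So the gain of a lift equals $\Val_{F,g}(\cC)-b$, up to these errors and the pairs among vertices with a common target. By \eqref{eq:t}, this proves (a).

For (b), let $\cC^*$ be a clustering of $H$ that maximizes its value minus $10\kappa D$ times the number of non-singleton home vertices. Its gain is at least $\Gamma(H)-10\kappa hD$, and it is half-dense. Its clusters have size at most $3D$, and a non-singleton cluster with a home vertex has size above $10\kappa D$. Call a cluster \emph{large} if it has at least $\kappa D$ home vertices, and \emph{small} otherwise.

\emph{Small clusters.} A small cluster other than a single home vertex has more than nine times as many non-home as home vertices. It meets only one clique, since otherwise its smallest piece of a clique would violate half-density. Two small clusters cannot meet the same clique in pieces $P_1,P_2$, since merging them would add at least $(1-\frac29-\frac1{81})|P_1||P_2|$ to the value.

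\emph{Large clusters.} These exist only if $h\ge\kappa D$. Let $u$ be a non-home vertex of a large cluster $S$, let $K$ be its clique, and let $P=K\cap S$. Then $|S\setminus P|\ge\kappa D$. By half-density:
\begin{itemize}
\item if $|P|\le|S\setminus P|/2$, then $e(V_0,u)\ge(|S\setminus P|-|P|)/2\ge\kappa D/4$;
\item otherwise $e(V_0,K)\ge|P||S\setminus P|/2\ge\kappa^2|K|D/4$.
\end{itemize}
Consider the family of sets $\{u\}$ of the first kind, and the family of cliques of the second kind. Each consists of at most $4h/\kappa^2$ disjoint sets $Y$ with $e(V_0,Y)\ge\kappa^2|Y|D/4$. Such a set lies in $X$ unless it receives fewer than half its expected number of draws. A fixed subfamily of total size at least $\kappa h$ expects at least $\kappa^3m/4$ draws, so all its sets fail with probability at most $e^{-\kappa^3m/32}$. By a union bound over subfamilies, w.h.p.\ at most $2\kappa h$ vertices of large clusters are outside $X$.

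Move each of these vertices to the small cluster of its clique, creating one if necessary. This loses at most $5D$ per vertex. Now each closed $K$ has $K\setminus X$ inside one cluster $S_K$. The rest of $S_K$ consists of members of $K\cap X$ and fewer than $\kappa D$ home vertices. All other clusters lie in $X$. Keep those, and make the vertices of each $S_K\cap X$ singletons, to obtain a clustering $\cC$ of $X$.

A home vertex $v\in S_K$ added at most $g(v)+2\kappa D+\err(v)$ by joining $K\setminus X$. The pairs inside the sets $S_K\cap X$, and the edges of $H[X]$ missing from $F$, number $O(\kappa hD)$ by \eqref{eq:t}. So $\Val_{F,g}(\cC)-b\ge\Gamma(H)-O(\kappa hD)$.
\end{proof}

\subsection{Reduction to bounded degree}

We prove Lemma~\ref{lem:solve} with error $O(\kappa'mD)$, and write $\kappa$ for $\kappa'$ and $X$ for $V(F)$.

The solver can handle bounded penalties. Attach to each $x$ a private clique of $g(x)$ new vertices, all adjacent to $x$. A clustering of $(F,g)$ extends at the same cost, with singletons joining their cliques. Conversely, restrict any clustering of the larger graph to $X$. If $x$ is not a singleton there, each vertex of its clique was either separated from $x$ or joined to a non-neighbor in $X$. So the cost does not increase.

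If $D<1/\kappa$, we run the solver $O(\log n)$ times and keep the best answer. Assume then that $D\ge1/\kappa$. Pad with isolated vertices so that $r=m/D$ is an integer. Fix integer constants $1/\kappa\le q\ll p\ll k\ll\Delta$.

\paragraph{The sample.}
Draw $q$ groups $S_1,\dots,S_q$, each of $kr$ independent uniform \emph{points} of $X$. Each point has \emph{mass} $\lambda=D/(qk)$. Two points are adjacent if their vertices are, and a point at $x$ has penalty $\lfloor g(x)/\lambda\rfloor$. Call this instance $F_S$. \emph{Trim} it by deleting the points of degree above $\Delta$, and run the solver, using singletons instead if they are better. Let $Z$ be $\lambda^2$ times the resulting cost. Then $Z/(mD)$ is bounded by a constant. The trimmed instance can be built in $O(\min\{m,r^2\})$ time, by reading lists or by pair queries.

\begin{claim}\label{cl:target}
In time $O(m+rT(n)\log n)$ we can compute an average $\bar Z$ of copies of $Z$ such that w.h.p.\ $\bar Z\le\alpha\,\OPT(F,g)+O(\kappa mD)$.
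\end{claim}
\begin{proof}
For a large constant $C$, draw $R=\lceil C\log n/r\rceil$ samples and solve each $\lceil C\log n/R\rceil$ times. The time bound follows from $R\min\{m,r^2\}=O(m+r\log n)$.

Let $\Psi=\min_Y(\OPT(F_S-Y)+\Delta|Y|)$, over sets $Y$ of points. Deleting points never raises the optimum, and an untrimmed point can be added as a singleton at cost at most $\Delta$. So the trimmed instance has optimum at most $\Psi$. Changing one point changes $\Psi$ by at most $\Delta$. Restricting an optimal clustering of $(F,g)$ to the sample gives $\lambda^2\E\Psi\le\OPT(F,g)+m$, where the last term pays for repeated vertices and is at most $\kappa mD$.

The samples contain $\Omega(C\log n)$ points in total. By McDiarmid's inequality, the average of $\lambda^2\Psi$ is w.h.p.\ at most $\OPT(F,g)+2\kappa mD$. Given the samples, the runs are independent, and Hoeffding's inequality finishes the proof.
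\end{proof}

\begin{claim}\label{cl:extend}
In time $O(m+rT(n))$ we can compute a clustering of $(F,g)$ of expected cost at most $\E Z+O(\kappa mD)$.
\end{claim}
\begin{proof}
Solve one sample. Label each point by its cluster, giving the label $\bot$ to singletons and trimmed points. We replace the groups one at a time. In round $i$, group $i$ becomes a copy of all of $X$, in which $x$ has mass $1/q$ and a label $\sigma_i(x)$. Every group always has total mass $m/q$.

Let $\mathcal V$ be the following quantity. Each pair of points in \emph{different} groups with the same label other than $\bot$ contributes the product of their masses, with sign $+$ if they are adjacent and $-$ if not. Each point at $x$ with label $\bot$ contributes its mass times $g(x)$. Put $\Sigma=|E(F)|+\sum_xg(x)$.

\emph{The start.} Up to $O(\kappa mD)$, the expectation of $\lambda^2$ times the number of edges plus the total penalty of $F_S$ is $\Sigma$. Edges inside groups have expected scaled weight at most $mD/q$. So do edges at trimmed points, because a degree has second moment at most $2(qk)^2$ and $\Delta$ is large. Hence initially $\E\mathcal V\ge\Sigma-\E Z-O(\kappa mD)$.

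\emph{Round $i$.} Among the other groups, let $s(c)$ be the mass with label $c$. Let $a(x,c)$ be the part of it adjacent to $x$, and let $a(x)$ be all the mass adjacent to $x$. A point of group $i$ at $x$ with label $c$ contributes its mass times
\[ u(x,c)=2a(x,c)-s(c),\qquad u(x,\bot)=g(x). \]
Draw $pr$ uniform \emph{probes} from each other group, each of mass $\omega=D/(qp)$. They give unbiased estimates $\hat s(c)$ and $\hat a(x,c)$. Put
\[ \hat u(x,c)=2\hat a(x,c)-\max\{s(c),\hat s(c)\},\qquad\hat u(x,\bot)=g(x). \]
Let $\sigma_i(x)$ maximize $\hat u(x,\cdot)$, preferring $\bot$ in ties, and let $f(x)=\min\{D,\max_c\hat u(x,c)\}\ge0$. Reading the lists of the probes computes all this in $O(m)$ time. A vertex choosing $c\ne\bot$ has $\hat a(x,c)>\hat s(c)/2$, and $\sum_x\hat a(x,c)\le D\hat s(c)$. So at most $2D$ vertices choose $c$.

For fixed $x$, and likewise for a point of $S_i$, the variable $a(x)$ has mean at most $D$ and variance at most $\lambda D$. By \eqref{eq:max}, $\E\max_c|\hat a(x,c)-a(x,c)|\le\sqrt{\omega D}\le\kappa D$. Therefore $\E u(x,\sigma_i(x))\ge\E f(x)-2\kappa D$.

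Now take a point of $S_i$ at $x$, with old label $c$. If $c=\bot$ or $u(x,c)\le0$, then $u(x,c)\le f(x)$. Otherwise $s(c)\le2a(x)$ and $u(x,c)\le a(x)$, so
\[ u(x,c)\le f(x)+2|\hat a(x,c)-a(x,c)|+|\hat s(c)-s(c)|+\max\{0,a(x)-D\}. \]
In this case the last three terms contribute $O(\kappa D)$ in expectation. Thus the round lowers $\E\mathcal V$ by $O(\kappa mD/q)$, provided that
\begin{equation}\label{eq:unif}
\E\bigl[\operatorname{avg}_{S_i}f-\operatorname{avg}_Xf\bigr]=O(\kappa D).
\end{equation}

The function $f$ depends on $S_i$ through the labels, so we approximate it within a small family that does not. Put $n_0=\lceil qp/\kappa\rceil$ and $L=\lceil n_0^2/\kappa\rceil$. At most $\kappa m$ vertices are adjacent to more than $n_0$ probes; call them \emph{crowded}. A \emph{code} gives each probe $y$ a color $\chi(y)\in[L]\cup\{\bot\}$ and an integer $z(y)\in[0,2n_0]$. It defines a function $f'$ as follows. For crowded $x$, put $f'(x)=D$. Otherwise $f'(x)$ is the largest of $g(x)$ and the numbers
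\[ \omega\bigl(2\,\#\{\text{probes adjacent to $x$ with color }\chi(y)\}-z(y)\bigr), \]
over probes $y$ adjacent to $x$ with $\chi(y)\ne\bot$, capped at $D$.

Color the labels other than $\bot$ at random. For a probe with label $c$, let $z(y)$ be the smaller of $2n_0$ and $\lfloor\max\{s(c),\hat s(c)\}/\omega\rfloor$. Then $f'\ge f$ everywhere. Also $f'(x)\le f(x)+\omega$, unless $x$ is crowded or two labels among its probes share a color. For uncrowded $x$, the latter has probability at most $\kappa$. So some code has $f'\ge f$ and $\operatorname{avg}_Xf'\le\operatorname{avg}_Xf+3\kappa D$.

The family of all $f'$ depends only on the positions of the probes, which are independent of $S_i$. It has $N_0\le((L+1)(2n_0+1))^{qpr}$ members. By Hoeffding's maximal inequality,
\[ \E\max_{f'}\bigl(\operatorname{avg}_{S_i}f'-\operatorname{avg}_Xf'\bigr)\le D\sqrt{\ln N_0/(2kr)}\le\kappa D, \]
since $k$ is large. This proves \eqref{eq:unif}.

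\emph{The end.} Each $x$ independently picks a uniform $i$ and takes the label $\sigma_i(x)$, with $\bot$ meaning a singleton. Pairs that pick different rounds, together with the singletons, have expected value at least $\mathcal V$. Pairs that pick the same round lose at most $mD/q$ in expectation, because each $\sigma_i$ has classes of size at most $2D$. So the expected value is at least $\Sigma-\E Z-O(\kappa mD)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
Compute $\bar Z$ and, independently, a clustering from Claim~\ref{cl:extend}. Its cost is $\sum_S\binom{|S|}2$, plus its penalties, plus the number of cut edges minus the number of uncut edges. We compute the first two terms exactly, and estimate the rest within $\kappa mD$ from random slots. Accept if the result is at most $\bar Z+C'\kappa mD$, for a suitable absolute constant $C'$. Otherwise repeat.

By Claim~\ref{cl:target}, an accepted clustering is good w.h.p. Since $\bar Z/(mD)$ is bounded, $\bar Z\ge\E Z-\kappa mD$ with probability bounded away from $0$. By Markov's inequality, the same is true of the independent event that the cost exceeds its mean by at most $\kappa mD$. So the expected number of attempts is constant.
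\end{proof}

\section{Correctness of the Output}

Fix the end of an update. Let $G^\circ$ be $G$ with every atom made a clique and all edges between different atoms removed. The baseline pays for every pair on which $G$ and $G^\circ$ differ. So every clustering $\cC$ has
\[ \cost(\cC)\le\cost(\cB)-\bigl(\Val_{G^\circ}(\cC)-\Val_{G^\circ}(\cB)\bigr). \]
Group the vertices labeled by band $j$ according to that label, and put every other member of an atom $K$ of the band in class $K$. These classes have size at most $5\theta_j$. Let $\gamma_j$ be their total value in $G^\circ$ minus $\sum_K\binom{|K|}2$, summed over the atoms of the band. Let $y_j$ be the number of guests that band $j$ labels.

A vertex is labeled only by its own band, or by higher bands as a guest. So the output arises by deleting such guests from the classes of lower bands. A guest of band $j$ costs at most $\sum_{i<j}5\theta_i\le10\theta_{j-1}$ in this way. Hence
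\begin{equation}\label{eq:out}
\cost(\text{output})\le\cost(\cB)-\sum_j(\gamma_j-10\theta_{j-1}y_j).
\end{equation}
Let $E_j$ be the set of edges of $G$ between $U_j$ and vertices of weight at most $\theta_j$. These sets are disjoint and outer, so $\sum_j|E_j|\le\cost(\cB)$. Put $\mu_j=n_j\theta_j/\sqrt\Lambda$. By \eqref{eq:nj}, $\sum_j\mu_j\le\xi W$.

\begin{lemma}\label{lem:built}
If band $j$ is built, then
\[ \gamma_j-10\theta_{j-1}y_j\ge\alpha\Gamma(H_j)-(\alpha-1+O(\xi))|E_j|-O(\mu_j)-|U_j|\theta_{j-1}/\xi. \]
\end{lemma}
\begin{proof}
If the band was built empty, then $\gamma_j=y_j=0$ and $\Gamma(H_j)\le5\theta_j\kappa n_j$. Otherwise let $Z$ consist of the hidden pool vertices omitted from the snapshot $H$, and the vertices counted by $c_j$ since then. Index $j$ has not been renewed in the meantime. So $h'\le2n_j$, and each of $\kappa hD$, $c_jD$, $|Z|\theta_j$ and $|X\setminus X'|\theta_j$ is $O(\mu_j)$.

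\emph{The snapshot is as good as $H_j$.} The owner of an edge of $H_j-Z$ is in band $j$ and has had no event since the snapshot. The other endpoint has an earlier timestamp, so it has had none either. Thus every edge of $H_j-Z$ is in $H-Z$, and the two graphs have the same atoms. By \eqref{eq:size}, $\Gamma(H)\ge\Gamma(H_j)-O(\mu_j)$.

\emph{The solution on the snapshot.} Let $e^*$ be the number of edges of $F[X']$ at home vertices, plus $\sum_{v\in V_0}g(v)$. On $X'$, cost and value add up to at most $b+e^*$. Penalties are at most $\theta_j$, and optimal clusters have size at most $5\theta_j$. So passing from $X$ to $X'$ lowers the maximum value by $O(\mu_j)$. The guarantee for $\cC'$ and Lemma~\ref{lem:local}(b) give
\[ \Val_{F,g}(\cC')-b\ge\alpha\Gamma(H)-(\alpha-1)e^*-O(\mu_j). \]
In step 4(b), adding singletons and breaking large clusters do not lower the value. Guests are adjacent only to home vertices, so isolating them loses at most $h\theta_{j-1}/\xi\le|U_j|\theta_{j-1}/\xi+O(\mu_j)$. Lifting loses $O(\mu_j)$, by Lemma~\ref{lem:local}(a).

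\emph{The solution now.} Apart from singletons and vertices of $Z$, the current classes are the clusters of the lift, and their edges in $H$ are edges of $G^\circ$. Each vertex of $Z$ affects the gain by $O(\theta_j)$. Therefore
\[ \gamma_j\ge\alpha\Gamma(H_j)-(\alpha-1)e^*-O(\mu_j)-|U_j|\theta_{j-1}/\xi. \]
Consider the edges of $F[X']$ at home vertices, together with the edges from each home vertex $v$ to $K_v\setminus X$. By Lemma~\ref{lem:local}(c), there are at least $e^*-O(\mu_j)$ of them. Each vertex meets at most $D$ of them, and those with no endpoint counted by $c_j$ are in $E_j$. So $e^*\le|E_j|+O(\mu_j)$.

\emph{Guests.} A labeled guest forms at least $\theta_{j-1}/(2\xi)$ pairs inside its cluster of $\cC'$. Each such pair is an edge counted by $e^*$ or a disagreement. Taking the opened cliques as clusters and everything else as singletons costs at most $e^*$, so $\cC'$ costs $O(e^*+\mu_j)$. Hence $\theta_{j-1}y_j=O(\xi)(|E_j|+\mu_j)$.
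\end{proof}

\begin{lemma}\label{lem:wait}
The sum of $\Gamma(H_j)$ over the waiting bands is $O(\xi)(\cost(\cB)+W)$.
\end{lemma}
\begin{proof}
By \eqref{eq:size}, $\Gamma(H_j)\le5\theta_j|U_j|\le5\theta_j(h'+\kappa n_j)$, where $h'$ is the scale of the last test. That test failed, so the tested set had at least $h'/(2\sqrt\Lambda)$ hidden vertices. Let $z_j\ge h'/(2\sqrt\Lambda)-\kappa n_j$ be the number of them not counted by $c_j$ since. They are still present, with weight at most $\theta_j$. At most $\theta_j$ updates have occurred, so each has at least $\Lambda\theta_j/2$ outer edges.

The thresholds grow geometrically, so summing vertex by vertex gives $\sum_j\Lambda\theta_jz_j\le8\cost(\cB)$. The sum in the lemma is therefore $O(\cost(\cB)/\sqrt\Lambda+\sum_j\mu_j)$.
\end{proof}

\begin{theorem}\label{thm:correct}
After every update, the output costs at most $(\alpha+\eps)\OPT$.
\end{theorem}
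\begin{proof}
A vertex $v\in U_j$ has $\theta_{j-1}\le w(v)$, and $\theta_{j-1}\le\xi^3w(v)$ unless it is in a margin. By (D5), $\sum_j|U_j|\theta_{j-1}/\xi=O(\xi)W$. Waiting bands have $\gamma_j=y_j=0$. So \eqref{eq:out} and Lemmas~\ref{lem:built} and~\ref{lem:wait} bound the cost by
\[ \alpha\Bigl(\cost(\cB)-\sum_j\Gamma(H_j)\Bigr)+O(\xi)(\cost(\cB)+W). \]
By Theorem~\ref{thm:bands} and (D4), this is at most $(\alpha+O(\eta))\OPT$.
\end{proof}

\section{Analysis of Time Efficiency}

\subsection{Amortizing the events}

\begin{lemma}\label{lem:events}
The amortized number of major events per update is $O(1)$, and that of descents is $O(\log n)$.
\end{lemma}
\begin{proof}
Descents lower the weight, so a vertex has $O(\log n)$ of them between major events. For major events we use the potential
\[ \Phi=|U|+\sum_K\Bigl(\frac{a_K}2+\frac{3\ell_K}\eta\Bigr). \]
An insertion or deletion raises $\Phi$ by at most $3/\eta$. An admission lowers it by $1/2$. Dissolving $K$ lowers it by at least $|K|/2$, since then $|K|\le2\ell_K/\eta$. It remains to show that creating $Q$ from $v$ lowers $\Phi$ by $\Omega(q)$, where $q=|Q|$.

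By \eqref{eq:Q}, resetting $A$ raises $\Phi$ by $O(\delta q/\eta^2)$. By \eqref{eq:Q} and (D2), every atom meeting $Q$ has size at most $2q$. So each atom member in $Q$ owns at most $4\beta q$ outer edges.

\emph{Case 1: every atom has $|K\cap Q|\le\eta^2q$.} Each vertex of $Q\setminus U$ has at least $|Q\setminus U|-(\eta^2+15\delta)q$ outer edges inside $Q\setminus U$. Counting these edges by their owners gives $|Q\setminus U|\le2\eta^2q$. So $\Phi$ changes by at most $-(1-2\eta^2)q+6\eta q+O(\delta q/\eta^2)\le-q/2$.

\emph{Case 2: some atom has $|K\cap Q|>\eta^2q$.} Looking at one vertex of $K\cap Q$ gives $|K\setminus Q|\le2\eta|K|+15\delta q\le3\eta|K|$. So $K$ is dissolved, and we include its dissolution in this step. Each vertex of $K\setminus Q$ has at least $|K|/2$ neighbors in $Q$, while at most $15\delta q^2$ edges leave $Q$. Hence $|K\setminus Q|\le30\delta q/\eta^2$.

Each vertex of $Q\setminus K$ has at least $|K|/2$ neighbors in $K$. By (D3) it owns at least $|K|/3>4\beta q$ of these edges, so it is in the pool. Thus $\Phi$ changes by at most
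\[ -|Q\setminus K|-a_K/2+O(\delta q/\eta^2). \]
The vertex $v\in Q\setminus K$ was not admitted, for one of two reasons. If $|N[v]\sym K|>\beta|K|/2$, then $|Q\setminus K|\ge\beta\eta^2q/3$. If $a_K+1>\eta s_K$, then $|Q\setminus K|+a_K/2\ge\eta^3q/3$. Either way $\Phi$ drops by at least $\beta\eta^2q/4$.
\end{proof}

\subsection{Amortizing the checks and the bands}

\begin{lemma}\label{lem:time}
The expected amortized update time is $O(T(n)\log n)$.
\end{lemma}
\begin{proof}
A major event takes $O(\log n)$ time, including its share of Algorithm~\ref{alg:settle} and its strikes. A descent takes $O(1)$ time. A scan happens only when a $\delta^2/8$ fraction of the level is stale, so its descents pay for it.

\emph{Checks.} Each check takes $O(\log n)$ time. A vertex has $d(v)>2^{i-1}$ when it enters $L_i$ and when it survives a scan. So scans of level $i$ are more than $2^{i-2}$ updates apart. Each affects at most $i+1$ levels. Hence the amortized number of pairs of a scan and an affected level is $O(\sum_i(i+1)2^{-i})=O(1)$.

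A check that passes is charged to the major event, scan or timeout that made the level due. There are $O(\sum_i\min\{1,\delta^{-3}2^{-i}\})=O(1)$ timeouts per update. When step 2(b) picks a vertex, the mean of $\varphi$ is at most $3\delta^2$, so it causes a major event with probability at least $1/2$. The expected amortized number of checks is therefore $O(1)$.

\emph{Bands.} Repeated tests of waiting bands cost $O(\sum_j(\log n)/\theta_j)=O(\log n)$ per update. Suppose index $j$ is renewed with counter value $c_j$. Until its next renewal, bands $j$ and $j+1$ have $O(c_j)$ pool vertices. This renewal causes at most one localization and one solution in each of them. With the first tests and the eventual erasure, the expected cost is
\[ O\bigl(\log n+c_j(1+2^{-jM}T(n)\log n)\bigr). \]
Between two major events, a vertex contributes $O(M)$ to each counter. Summing over $j$, the second term costs $O(T(n)\log n)$ per major event.

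Consider the first term. If $c_j$ counted a major event in blocks $j-1,j,j+1$, charge that event, which is charged at most three times. If it counted a descent, charge the corresponding pair of a scan and a level. Otherwise it counted only struck guests. Guests enter $X_j$ only when $h\ge\kappa D$, so $c_j>\kappa n_j=\Omega(2^{jM})$, and the second term dominates.
\end{proof}

\subsection{Robustness and long update sequences}\label{sec:robust}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Divide the updates into epochs of $n$ updates. At the start of an epoch, discard the whole state, reset every vertex and renew every index. In the analysis this counts as at most $n$ insertions, charged to the previous epoch. If an epoch uses more than $B=n^{c+2}T(n)$ steps, output singletons until it ends.

Every estimate and subroutine uses fresh random bits, and its guarantee concerns only the graph and state at the time of the call. So we can make it fail with probability at most $n^{-c}/(2B^2)$, conditioned on the whole history. The lemmas above hold for every update sequence as long as no call has failed, whatever the adversary knows.

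Some call of the epoch fails with probability at most $n^{-c}/(2B)$, which adds $O(1)$ to the expected time. By Lemma~\ref{lem:time} and Markov's inequality, the epoch reaches $B$ steps without a failure with probability $o(n^{-c})$. Theorem~\ref{thm:correct} now gives the approximation guarantee.

The only random repetitions are those of step 2(b) and of Lemma~\ref{lem:solve}. Each ends within $O(\log n)$ attempts w.h.p. So over polynomially many updates, the amortized time is also $O(T(n)\log^2n)$ w.h.p.
\end{proof}

\appendix

\section{A Linear-Time Solver for Bounded-Degree Graphs}\label{app:solver}

A \emph{fractional cover} of a vertex set $R$ gives weights $z_S\ge0$ to subsets of $R$, with $\sum_{S\ni u}z_S=1$ for all $u$. Its distances are $x_{uv}=1-\sum_{S\ni u,v}z_S$. Its objective $\operatorname{obj}(z)$ is the sum of $x_{uv}$ over edges and $1-x_{uv}$ over non-edges.

Given functions $b^+$ and $b^-$, the \emph{budget} of a pair is $b^+(x_{uv})$ for an edge and $b^-(x_{uv})$ for a non-edge. Let $B(z)$ be the total budget. For $C\subseteq R$, let $\psi(C)$ be the number of non-edges inside $C$, plus $e(C,R\setminus C)$, minus the budgets of all pairs meeting $C$.

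\begin{proposition}[Azizeddin and Kipouridis \cite{AK}]\label{prop:AK}
There are $\lambda>0$ and functions $b^\pm:[0,1]\to[0,2]$ with $6$-Lipschitz derivatives, $b^+(0)=b^-(1)=0$, $3/4<(b^+)'<3$ and $(b^-)'<0$, such that the following hold for every graph and fractional cover $z$.
\begin{enumerate}[label=(\roman*)]
\item Give each set $S$ an independent exponential clock of rate $z_S$. Assign each vertex to the first set containing it that rings by time $\lambda$. Then the expectation of the cost of the decided pairs, plus the budget of the pairs of unassigned vertices, is at most $\frac43\operatorname{obj}(z)$.
\item Suppose $R\ne\emptyset$, and for no $u$ is there a cover of smaller budget with the same restriction to $R\setminus\{u\}$. Then $\psi(C)\le0$ for some nonempty $C$.
\end{enumerate}
\end{proposition}

The functions are those of their equation (3.2) and Lemma 3.2, and (i) is their Lemma 4.2. Part (ii) is the guarantee of one iteration of their pivot phase (their Sections 2.1 and 4) when no node move is applied. Indeed, their sequences of node moves change the memberships of one vertex, and are applied only if they lower the budget.

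Greedily removing a cluster that pays for itself is suggested in \cite{GS}. The difficulty is that (ii) needs exact local optimality, which we cannot reach in linear time. Doubling every vertex supplies the necessary slack.

\begin{lemma}
A $(4/3,1)$-solver exists.
\end{lemma}
\begin{proof}
Fix $\Delta$ and $\eps'$. Choose $s_0\ge2\Delta+1$ with $(s_0-\Delta)\min|(b^-)'|\ge3\Delta$, and a large integer $k\ge48s_0$. We store a cover as a multiset of sets of size at most $s_0$, each of weight $1/k$.

\emph{The LP.} Maximize $\sum_S\val(S)z_S$ subject to $\sum_{S\ni u}z_S\le1$, over connected sets of positive value and size at most $2\Delta+1$. The optimum is at least $|E|-\OPT$. This packing LP has bounded coefficients and boundedly many nonzeros in each row and column. Kuhn, Moscibroda and Wattenhofer \cite{KMW} solve such LPs to any fixed relative accuracy in a constant number of distributed rounds, hence in $O(m)$ sequential time. Round down to multiples of $1/k$ and fill up with singletons. This gives a cover with $\operatorname{obj}(z)\le\OPT+\eps'm/2$. Apply (i), and restrict the cover to the set $R$ of unassigned vertices.

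\emph{Local steps.} A \emph{move} at $u$ removes $u$ from its $k$ sets and adds it to $k$ distinct \emph{candidates}. The candidates are its former sets, the other sets of size below $s_0$ that contain a neighbor of $u$, and $k$ empty sets. If $\tau k$ of the chosen sets are not former ones, the move is \emph{improving} when it lowers $B$ by more than $\tau/8$. While $R\ne\emptyset$, we either make an improving move, or output and remove a connected set $C$ with $|C|\le3\Delta+1$ and $\psi(C)\le0$.

The sets removed cost at most the initial budget in total, so the expected cost is at most $\frac43\operatorname{obj}(z)$. The budget is $O(m)$ and never increases, and an improving move lowers it by at least $1/(8k)$. So there are $O(m)$ steps. Each affects the available steps at only $O(1)$ vertices, so a work list gives time $O(m)$.

\emph{A step always exists.} Suppose no move is improving. Replace each vertex by two adjacent twins, in the graph and in every set. We check the hypothesis of (ii) for this doubled instance.

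Let one twin of $u$ change its memberships, taking a fraction $p_j$ of each set $j$, and let $\tau$ be its new distance to the other twin. The budget changes by $2\Theta+b^+(\tau)$, where $\Theta$ is the change caused by the same reassignment of $u$ in the original instance. By the choice of $s_0$, shifting weight from a non-candidate to the empty sets does not raise $\Theta$ or change $\tau$. So we may assume that only candidates are used, with $\sum_jp_j=k$.

Choose exactly $k$ candidates at random, with marginals $p_j$ and pairwise nonpositive correlations \cite{Sri}. This is a move, and its parameter has mean $\tau$. The variances of the new distances sum to at most $s_0\sum_jp_j(1-p_j)/k^2\le2s_0\tau/k$. So its expected budget change is at most $\Theta+6s_0\tau/k$. As no move is improving, $\Theta\ge-\tau/8-6s_0\tau/k\ge-\tau/4$. Hence $2\Theta+b^+(\tau)\ge-\tau/2+3\tau/4\ge0$.

By (ii), the doubled instance has a nonempty set $C_2$ with $\psi(C_2)\le0$. Put each $u$ in a random set $C$ independently, with probability equal to the fraction of its twins in $C_2$. Twin pairs have no budget, so $4\,\E\psi(C)\le\psi(C_2)\le0$. Since $\psi(\emptyset)=0$, some nonempty $C$ has $\psi(C)\le0$.

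Take a minimal such $C$. For any split $C=C'\cup C''$, the difference $\psi(C)-\psi(C')-\psi(C'')$ is negative. Each crossing non-edge adds at least $1$ to it, and each crossing edge adds at least $-2$. So $C$ is connected and $|C|\le3\Delta+1$.
\end{proof}

\section{Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a) and (b)]
Let the ratio be $\alpha$, and put $d=\lfloor n/3\rfloor$. Insert two cliques $K_0,K_1$ of size $d$, and pair up their vertices. Then, $d$ times, insert and delete a vertex $v$ adjacent to exactly one vertex of each pair. The neighbors of $v$ form a string of $d$ bits. List them in the order of the pairs, and put $v$ last in their lists. Each query then reveals at most one bit.

Suppose all but $f<d/(2\alpha+2)$ bits equal $b$. Then $\OPT\le2f$. If the cluster of $v$ has at least as many vertices of $K_{1-b}$ as of $K_b$, the cost is at least $d-2f>2\alpha f$. So an $\alpha$-approximation determines $b$.

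For (b), make all bits $0$. An algorithm that reads fewer than $d/(2\alpha+2)$ bits in some round would behave identically if the unread bits were $1$, and it errs on one of the two inputs.

For (a), choose $b$ uniformly in each round, and flip each bit independently with probability $1/(8\alpha+8)$. The algorithm then tests between two fixed Bernoulli distributions with error at most $1/n+e^{-\Omega(n)}$, and earlier rounds give it no information. By Wald's bound \cite{Wal}, such a sequential test uses $\Omega(\log n)$ samples in expectation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(c)]
Put $m=\lfloor n/3\rfloor$ and $L=\lceil m^{2/3}\rceil$. Suppose each update makes at most $t\le m^{1/4}$ queries. Insert $m$ pairwise non-adjacent \emph{hubs}, then $a_1,\dots,a_m$, then $b_1,\dots,b_L$. Every $a$ and $b$ is adjacent to all hubs, and $b_i$ is adjacent to $a_{\pi(i)}$ for a uniform injection $\pi$. Finally delete the hubs. Now $\OPT=0$, so a correct output determines $\pi$.

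At every step, order the list of each $a$ and $b$ by an independent random permutation of the current hubs and one extra slot. That slot holds the partner, and is omitted if there is none. Hub lists are in insertion order. Call a matched pair \emph{exposed} if a neighbor query returns one of its extra slots, or if its $a$-vertex is named in a query while the $b$'s are being inserted.

With $j\ge2t$ hubs present, a query finds a new extra slot with probability at most $2/j$. So $O(t\log m+t^2)$ pairs are exposed in the first way, in expectation. At most $2Lt$ vertices are named during the insertion of the $b$'s. By symmetry, each new one not already exposed is in the image of $\pi$ with probability at most $2L/m$. So $O(L^2t/m)$ pairs are exposed in the second way. Both bounds are $o(L)$.

We can therefore fix the coins and the permutations so that, for half of all $\pi$, the output is correct and $o(L)$ pairs are exposed. For such $\pi$ the whole run can be replayed from three pieces of information: the image of $\pi$, the exposed pairs, and the positions among the $Q=O(m^{5/4})$ queries at which a pair query first confirms a matched pair. Hence
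\[ \tfrac12\tbinom mL\,L!\le\tbinom mL\,m^{o(L)}(eQ/L)^L. \]
This gives $L\le m^{7/12+o(1)}$, a contradiction.
\end{proof}

\end{document}
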